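\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\N}{\mathcal N}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\MIN}{\mathcal{MIN}}
\newcommand{\vt}{\mathbin{\bar\otimes}}

\begin{document}
\title[Von Neumann equivalence and the mapping class group]{The mapping class group from the viewpoint of von Neumann equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
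Let $M$ be a compact orientable surface of genus $g$ with $p$ boundary components, where $3g+p-4>0$. We prove that a countable group which is von Neumann equivalent to the mapping class group of $M$ is isomorphic to it up to finite kernels and finite index. This extends Kida's classification and rigidity theorems from measure equivalence to a relation which also includes isomorphism of group von Neumann algebras. As a consequence, these mapping class groups are $W^*$-superrigid whenever their center is trivial. The proof attaches a quantum automorphism of the curve complex to each self coupling and shows that it is classical.
\end{abstract}

\maketitle

\section{Introduction}

For a compact, connected, orientable surface $M$, let $\Gamma(M)$ be its \emph{mapping class group}, consisting of the orientation-preserving diffeomorphisms of $M$ modulo isotopy. Isotopies need not fix the boundary pointwise. The purpose of this paper is to determine the groups which are von Neumann equivalent to $\Gamma(M)$. This relation, due to Ishan-Peterson-Ruth, is obtained from Gromov's measure equivalence by allowing the measure space to be noncommutative. All discrete groups below are countable.

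\begin{defn}[\cite{IPR}]
Let a discrete group $L$ act on a von Neumann algebra $\N$ by automorphisms $\theta_l$. A \emph{fundamental domain} for $L$ is a projection $q\in\N$ with $\sum_{l\in L}\theta_l(q)=1$. A \emph{coupling} of discrete groups $\Gamma$ and $\Lambda$ is a non-zero von Neumann algebra $\N$ with a faithful normal semifinite trace $\Tr$ and a trace-preserving action of $\Gamma\times\Lambda$, such that each of $\Gamma$ and $\Lambda$ has a fundamental domain of finite trace. If a coupling exists, the two groups are called \emph{von Neumann equivalent}.
\end{defn}

It is shown in \cite{IPR} that this is an equivalence relation. Measure equivalent groups have an abelian coupling. In particular, this applies to \emph{almost isomorphic} groups, that is, groups which become isomorphic after passing to subgroups of finite index and to quotients by finite normal subgroups. Two groups are also von Neumann equivalent if their von Neumann algebras $L\Gamma$ and $L\Lambda$ are isomorphic.

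Let us review the earlier results. We write $M=M_{g,p}$ if $M$ has \emph{type} $(g,p)$, that is, genus $g$ and $p$ boundary components, and put $\kappa(M)=3g+p-4$. For surfaces with $\kappa(M)\geq0$, Kida \cite[Theorem 1.1]{Kida1} proved that $\kappa(M)$ and $\max\{g,2\}$ are measure equivalence invariants of $\Gamma(M)$. In \cite{Kida2} he showed that if $\kappa(M)>0$, then every group measure equivalent to $\Gamma(M)$ is almost isomorphic to it. Chifan-Kida \cite{CK} obtained the same rigidity for several normal subgroups, and Gurieva \cite{Gur} recently treated measurable embeddings of $\Gamma(M)$ into itself. These works are concerned with abelian couplings and give no information about isomorphisms of group von Neumann algebras. For crossed products by actions on probability spaces, rigidity was proved in genus at most $2$ by Chifan-Ioana-Kida \cite{CIK}.

The first groups which are determined by their von Neumann algebras were constructed by Ioana-Popa-Vaes \cite{IPV}, and examples with property (T) were found by Chifan-Ioana-Osin-Sun \cite{CIOS}. A recent preprint \cite{OAI1} describes the finite index correspondences between group factors of property (T) lattices and those of other groups. On the side of flexibility, the preprint \cite{OAI2} asserts that the free groups of rank $2$ and of infinite rank have isomorphic von Neumann algebras. These two groups are not measure equivalent \cite{Gab}. Granting \cite{OAI2}, von Neumann equivalence is therefore strictly coarser than measure equivalence, and $\ell^2$-Betti numbers are not proportional under it. Neither preprint is used in our proofs.

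Let $C=C(M)$ be the curve complex of $M$. If $\kappa(M)>0$, then its automorphism group $\Aut(C)$ is almost isomorphic to $\Gamma(M)$ (see Theorem \ref{thm-aut}). Our main result is the following:

\begin{thm}\label{thm-main}
Let $M$ be a surface with $\kappa(M)>0$. A discrete group $\Lambda$ is von Neumann equivalent to $\Gamma(M)$ if and only if there is a homomorphism $\Lambda\to\Aut(C)$ whose kernel is finite and whose image has finite index.
\end{thm}

The range of surfaces is optimal. If $\kappa(M)=0$, then $\Gamma(M)$ is almost isomorphic to $SL(2,\mathbb Z)$, and so it is measure equivalent to the fundamental group of a closed hyperbolic surface. For the classification of the mapping class groups among themselves, we obtain:

\begin{cor}\label{cor-class}
Let $M^1$ and $M^2$ be surfaces of different types with $\kappa(M^1),\kappa(M^2)\geq0$. Then $\Gamma(M^1)$ and $\Gamma(M^2)$ are von Neumann equivalent if and only if the two types form one of the pairs
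\[\{(0,4),(1,1)\},\qquad\{(0,5),(1,2)\},\qquad\{(0,6),(2,0)\}.\]
\end{cor}

For isomorphisms of von Neumann algebras, no finite ambiguity remains. We denote by $u_\gamma\in L\Gamma$ and $v_\lambda\in L\Lambda$ the canonical unitaries, and by $(L\Gamma)^t$ the amplification of the factor $L\Gamma$ by $t>0$.

\begin{thm}\label{thm-wstar}
Let $M$ be a surface with $\kappa(M)>0$ and let $\Gamma$ be a subgroup of finite index in $\Aut(C)$. Suppose that $\Lambda$ is a discrete group, $t>0$, and $\Theta\colon L\Lambda\to(L\Gamma)^t$ is an isomorphism. Then $t=1$, and there are a group isomorphism $\delta\colon\Lambda\to\Gamma$, a character $\chi$ of $\Lambda$ and a unitary $w\in L\Gamma$ such that
\[\Theta(v_\lambda)=\chi(\lambda)\,w^*u_{\delta(\lambda)}w\qquad(\lambda\in\Lambda).\]
\end{thm}

This is $W^*$-superrigidity in the strong sense of \cite{IPV}. It applies to $\Gamma(M)$ itself unless $M$ is of type $(1,2)$ or $(2,0)$, where $\Gamma(M)$ has non-trivial center. Thus the mapping class group of a closed surface of genus at least $3$ is determined by its von Neumann algebra among all groups, and this factor has trivial fundamental group. We do not treat the different question of whether all free ergodic probability-measure-preserving actions of $\Gamma(M)$ are determined by their crossed products.

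We describe the proof and the origin of its ideas. As in \cite{Kida2}, we first show that every self coupling lies equivariantly over $\Aut(C)$. We then pass to arbitrary couplings by the method of Furman \cite{Fur} (see also \cite{MS}). Both steps must be redone, because a noncommutative coupling has no points and no orbit equivalence relation.

In place of invariant Borel maps for subrelations, we use equivariant families of positive operators indexed by curves. They are constructed from Kida's theorem on amenability of the action on $\partial C$. The passage to a boundary along a commuting subgroup follows Ozawa \cite{Oza} and Sako \cite{Sako}; for related uses of boundaries, see \cite{IPR} and \cite{HHL}. A trace argument shows that the operators are projections, and that they form a quantum automorphism of $C$ in the sense of the theory of quantum permutations \cite{Wang}, \cite{LMR}, \cite{RV}. The central point is that these projections commute (Theorem \ref{thm-classical}). Here we use a device familiar from Schmidt's work on finite graphs \cite{Sch}, which proves commutation by showing that triple products vanish.

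The paper is arranged as follows. Section \ref{sec-pre} collects facts about the curve complex and about couplings. In Section \ref{sec-amen} we construct the families of positive operators. Section \ref{sec-quantum} is combinatorial and deals with quantum automorphisms of $C$. In Section \ref{sec-self} we apply both to self couplings, and in Section \ref{sec-class} we prove the results stated above.

Throughout, $e$ is the identity element of a group and $L_i$ is the stabilizer of a point $i$ in a group $L$. Infinite sums of operators are taken in the strong topology.

\section{Preliminaries}\label{sec-pre}

\subsection{The curve complex}

Let $\kappa(M)>0$. A \emph{curve} is an isotopy class of essential, non-peripheral simple closed curves on $M$. We denote by $V$ the set of curves, by $i(\cdot,\cdot)$ the geometric intersection number, and by $T_c$ the Dehn twist about $c\in V$. We write $c\sim d$ if $c\neq d$ and $i(c,d)=0$. The curve complex $C$ is the flag complex of this graph, and we identify the two. Let $S(M)$ be the set of simplices of $C$. The maximal simplices are the pants decompositions, and they have $\kappa(M)+1$ vertices.

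\begin{thm}[\cite{Iva}, \cite{Kor}, \cite{Luo}]\label{thm-aut}
Let $\kappa(M)>0$. The natural homomorphism from the extended mapping class group of $M$ to $\Aut(C)$ has finite kernel and image of finite index. It is an isomorphism unless $M$ is of type $(1,2)$ or $(2,0)$. Moreover, $C(M_{1,2})\cong C(M_{0,5})$ and $C(M_{2,0})\cong C(M_{0,6})$.
\end{thm}

Hence it suffices to prove Theorems \ref{thm-main} and \ref{thm-wstar} when $M$ is of neither type $(1,2)$ nor type $(2,0)$. We assume this from now on. We put $G=\Aut(C)$ and regard $\Gamma(M)$ as a subgroup of index $2$ in $G$.

\begin{lem}\label{lem-twist}
Let $\Gamma$ be a subgroup of finite index in $\Gamma(M)$.
\begin{enumerate}
\item[(i)] If $\sigma\in S(M)$ and $c\in V\setminus\sigma$, then $c$ has an infinite orbit under the pointwise stabilizer of $\sigma$ in $\Gamma$.
\item[(ii)] For $d\in V$, the group $\Gamma_d$ is non-amenable and commutes with the infinite group $\Gamma\cap\langle T_d\rangle$.
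\item[(iii)] For $g\in G\setminus\{e\}$, the set $\{\gamma g\gamma^{-1}:\gamma\in\Gamma\}$ is infinite.
\end{enumerate}
\end{lem}

\begin{proof}
We use standard properties of Dehn twists \cite[Chapter 3]{FM}. In (i), there is a curve $b$ with $i(b,c)\neq0$ which intersects no curve of $\sigma$. The curves $T_b^nc$ are distinct, and a non-zero power of $T_b$ lies in $\Gamma$. For (ii), take two intersecting curves disjoint from $d$. Suitable powers of their twists generate a non-abelian free subgroup of $\Gamma_d$. An orientation-preserving mapping class fixing $d$ commutes with $T_d$. If the set in (iii) were finite, then $g$ would commute with a non-zero power of each twist, and so would fix every curve.
\end{proof}

\subsection{The Thurston boundary}

Let $\PMF$ be the Thurston boundary of $M$ \cite{FLP}. Let $\MIN$ be the Borel set of those $F\in\PMF$ with $i(F,c)\neq0$ for all $c\in V$, and let $\partial C$ be the Gromov boundary of $C$. We need the following results, of which the first is due to Klarreich \cite{Kla}.

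\begin{thm}[{\cite[Sections 3.2 and 4.4, Theorems 1.4 and 1.5]{Kida1}}]\label{thm-kida}
\mbox{}
\begin{enumerate}
\item[(i)] There is a continuous $\Gamma(M)$-equivariant map $\pi\colon\MIN\to\partial C$ such that $\pi(F)=\pi(F')$ whenever $i(F,F')=0$.
\item[(ii)] For $F\in\PMF\setminus\MIN$, let $H(F)$ be the set of curves $c$ such that every $F'\in\PMF$ with $i(F',c)\neq0$ satisfies $i(F',F)\neq0$. Then $H$ is a $\Gamma(M)$-equivariant Borel map into $S(M)$.
\item[(iii)] The Borel space $\partial C$ is standard, and the action of $\Gamma(M)$ on $(\partial C,\mu)$ is amenable for every quasi-invariant probability measure $\mu$. In particular, there is an equivariant unital positive map $\ell^\infty(\Gamma(M))\to L^\infty(\partial C,\mu)$.
\item[(iv)] The group $\Gamma(M)$ is exact.
\end{enumerate}
\end{thm}

For a discrete group $\Gamma$, let $\Delta=\beta\Gamma\setminus\Gamma$ be the remainder of the Stone-\v Cech compactification, so that $C(\Delta)=\ell^\infty(\Gamma)/c_0(\Gamma)$. The group $\Gamma$ acts on $\Delta$ both from the left and from the right.

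\begin{lem}\label{lem-psi}
Let $\Gamma$ be a subgroup of finite index in $\Gamma(M)$. There is a Borel map $\psi\colon\Delta\to\partial C\sqcup S(M)$ such that $\psi(\gamma xs)=\gamma\psi(x)$ for all $\gamma,s\in\Gamma$ and $x\in\Delta$.
\end{lem}

\begin{proof}
Fix a point $X$ of the Teichm\"uller space and let $\ell_X\colon V\to\mathbb R_{>0}$ be its hyperbolic length function. The orbit map $\gamma\mapsto\gamma X$ extends to a continuous map from $\beta\Gamma$ into the Thurston compactification. Since the action on the Teichm\"uller space is proper, we get a continuous map $\Delta\ni x\mapsto F_x\in\PMF$ with $F_{\gamma x}=\gamma F_x$.

Fix $s\in\Gamma$. By Wolpert's lemma \cite[Lemma 12.5]{FM}, there is $D\geq1$ with $D^{-1}\ell_X\leq\ell_{sX}\leq D\ell_X$. Then $D^{-1}\ell_{\gamma X}\leq\ell_{\gamma sX}\leq D\ell_{\gamma X}$ for all $\gamma\in\Gamma$. Choose $c_0\in V$ with $i(F_x,c_0)\neq0$, divide by $\ell_{\gamma X}(c_0)$, and let $\gamma$ tend to $x$. We obtain representatives of $F_x$ and $F_{xs}$ satisfying
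\[D^{-1}i(F_x,\cdot)\leq i(F_{xs},\cdot)\leq D\,i(F_x,\cdot)\]
on $V$. As weighted curves are dense, this holds on all measured foliations. Thus $i(F_x,\cdot)$ and $i(F_{xs},\cdot)$ have the same zeros.

If $F_x\in\MIN$, it follows that $F_{xs}\in\MIN$ and $i(F_{xs},F_x)=0$, so that $\pi(F_{xs})=\pi(F_x)$. Otherwise $F_{xs}\notin\MIN$ and $H(F_{xs})=H(F_x)$. We define $\psi(x)$ to be $\pi(F_x)$ in the first case and $H(F_x)$ in the second.
\end{proof}

\subsection{Generalities for couplings}

We write $\theta$ for every action on a coupling, and $\N^L$ for the algebra of elements fixed by a group $L$. In a coupling of $\Gamma$ and $\Lambda$, we denote by $q$ and $\hat q$ fundamental domains of finite trace for $\Gamma$ and $\Lambda$, respectively. We put $q_x=\theta_x(q)$ for $x\in\Gamma$. Since $1=\sum_xq_x$, a coupling has a faithful normal state. Every subgroup $L$ of $\Gamma$ has a fundamental domain, namely the sum of the $q_x$ over representatives $x$ of the cosets $Lx$. The same holds for subgroups of $\Lambda$.

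Suppose that a group $L$ acts on $(\N,\Tr)$, preserving the trace, with a fundamental domain $w$. For positive $a\in\N^L$ put
\[\Tr_L(a)=\Tr(waw).\]
If $w'$ is another fundamental domain and $b\in\N^L$, then
\[\Tr(wb^*bw)=\sum_{l\in L}\|\theta_l(w')bw\|_2^2=\sum_{l\in L}\|w'b\,\theta_l^{-1}(w)\|_2^2=\Tr(w'bb^*w').\]
Hence $\Tr_L$ is a faithful normal trace on $\N^L$ which does not depend on $w$. In particular, it is invariant under all trace-preserving automorphisms of $\N$ commuting with $L$.

By a \emph{positive partition} we mean a countable family $(a_j)_{j\in J}$ of positive elements with sum $1$. If its members are projections, we call it an \emph{orthogonal partition}. When a group $L$ acts on $J$, the partition is \emph{$L$-equivariant} if $\theta_l(a_j)=a_{lj}$ for all $l$ and $j$. The next lemma will also be used with the roles of $\Gamma$ and $\Lambda$ exchanged.

\begin{lem}\label{lem-mass}
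Let $\N$ be a coupling of $\Gamma$ and $\Lambda$.
\begin{enumerate}
\item[(i)] If $(a_j)_{j\in J}$ is a $\Gamma$-equivariant positive partition, then $\Tr_{\Gamma_j}(a_j)\leq\Tr(q)$ for each $j$.
\item[(ii)] Let $L\leq\Gamma$ and $K\leq\Lambda$. Let $a\in\N^{L\times K}$ be positive with $\Tr_L(a)<\infty$, and let $(b_j)_{j\in J}$ be a $K$-equivariant positive partition in $\N^L$. Then $ab_j=0$ whenever the orbit $Kj$ is infinite.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x$ run through representatives of the cosets $\Gamma_jx$. The points $x^{-1}j$ are distinct, and so
\[\Tr_{\Gamma_j}(a_j)=\sum_x\Tr(q_xa_jq_x)=\sum_x\Tr(qa_{x^{-1}j}q)\leq\Tr(q).\]
In (ii), the non-negative function $j\mapsto\Tr_L(a^{1/2}b_ja^{1/2})$ is $K$-invariant and has the finite sum $\Tr_L(a)$. It therefore vanishes on infinite orbits.
\end{proof}

\begin{lem}\label{lem-unique}
Let $\Gamma$ be a subgroup of finite index in $G$, and let $\rho\colon\Lambda\to G$ be a homomorphism with image of finite index. Let $\Gamma\times\Lambda$ act on $G$ by $(\gamma,\lambda)g=\gamma g\rho(\lambda)^{-1}$. Then a coupling of $\Gamma$ and $\Lambda$ contains at most one $(\Gamma\times\Lambda)$-equivariant positive partition indexed by $G$, and such a partition is orthogonal.
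\end{lem}

\begin{proof}
Let $(a_g)$ and $(b_g)$ be two such partitions and fix $g\in G$. By Lemma \ref{lem-mass} (i), we have $\Tr(a_g)<\infty$. Hence $h\mapsto\Tr(a_g^{1/2}b_ha_g^{1/2})$ is a summable function on $G$, and it is invariant under the stabilizer of $g$ in $\Gamma\times\Lambda$. This stabilizer moves $h$ to the points $\gamma(hg^{-1})\gamma^{-1}g$ with $\gamma\in\Gamma\cap g\rho(\Lambda)g^{-1}$. If $h\neq g$, there are infinitely many of them by Lemma \ref{lem-twist} (iii). Thus $a_gb_h=0$ for $g\neq h$, and so $a_g=a_gb_g=b_g$. In particular $a_g=a_g^2$.
\end{proof}

\section{Amenability and families indexed by curves}\label{sec-amen}

The aim of this section is Proposition \ref{prop-curves}. It is a substitute for the assertion that a certain subrelation is reducible in the sense of \cite{Kida1}. We first prove two lemmas which do not involve surfaces.

\subsection{A criterion for amenability}

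The following lemma uses a known relation between equivariant positive maps and reduced crossed products (compare \cite{BEW}).

\begin{lem}\label{lem-amen}
Let $\N$ be a coupling of an exact group $\Gamma$ and a discrete group $\Lambda$, and let $K\leq\Lambda$. If there is a non-zero positive $\Gamma$-equivariant linear map $\Psi\colon\ell^\infty(\Gamma)\to\N^K$, then $K$ is amenable.
\end{lem}

\begin{proof}
The element $\Psi(1)\in\N^{\Gamma\times K}$ is non-zero. Choose a non-zero spectral projection $z$ on which it is bounded below. After multiplying $\Psi$ on both sides by the inverse square root of $\Psi(1)z$ in $z\N z$, we may assume that $\Psi$ is a unital map into $z\N^Kz$. It is completely positive because its domain is abelian.

Let $R$ be the $C^*$-algebra of right multiplications by elements of $\N$ on $L^2(\N)$, and let $U_g$ be the unitary on $L^2(\N)$ induced by $\theta_g$. The subspace $\mathcal H=zL^2(\N)$ is invariant under $R$ and under $U_g$ for $g\in\Gamma\times K$. The commutant of $R$ on $\mathcal H$ is $z\N z$.

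Let $w\in\N$ be a fundamental domain for $K$. It commutes with $R$, and $L^2(\N)=\bigoplus_{k\in K}U_kwL^2(\N)$. Hence $(R,U|_K)$ is a regular covariant representation. We thus have a representation of the reduced crossed product $B=R\rtimes_rK$ on $L^2(\N)$, and so on $\mathcal H$. It is covariant for the natural action of $\Gamma$ on $B$.

The range of $\Psi$ commutes with $B$. Therefore $b\otimes f\mapsto b\Psi(f)$ defines a $\Gamma$-equivariant unital completely positive map $B\otimes\ell^\infty(\Gamma)\to\mathbb B(\mathcal H)$. By Stinespring's construction, it extends to a completely positive map on the full crossed product by $\Gamma$, which sends $(b\otimes f)\gamma$ to $b\Psi(f)U_\gamma$. Since $\Gamma$ is exact, it acts amenably on $\beta\Gamma$, and this full crossed product equals the reduced one \cite[Theorems 5.1.7 and 4.3.4]{BO}. By restriction, we see that $R$, $U|_K$ and $U|_\Gamma$ define a representation on $\mathcal H$ of
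\[B\rtimes_r\Gamma=A\rtimes_rK,\qquad\text{where }A=R\rtimes_r\Gamma.\]

By Arveson's theorem, this representation extends to a unital completely positive map $\Xi$ on $(A\otimes\ell^\infty(K))\rtimes_rK$. The subalgebra $A\rtimes_rK$ lies in the multiplicative domain of $\Xi$. Hence $f\mapsto\Xi(1\otimes f)$ is a $K$-equivariant map from $\ell^\infty(K)$ into the commutant of $A$ on $\mathcal H$, which is $z\N^\Gamma z$. The trace $\Tr_\Gamma$ is finite and $K$-invariant. Thus $f\mapsto\Tr_\Gamma(\Xi(1\otimes f))/\Tr_\Gamma(z)$ is an invariant mean on $K$.
\end{proof}

\subsection{Limits along a commuting subgroup}

\begin{lem}\label{lem-limit}
Let $\N$ be a coupling of $\Gamma$ and $\Lambda$, and let $K\leq\Lambda$ be a subgroup with infinite centralizer in $\Lambda$. Then there is a unital positive linear map $\Phi$ from the bounded Borel functions on $\Delta=\beta\Gamma\setminus\Gamma$ into $\N$ with the following properties:
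\begin{enumerate}
\item[(i)] $\Phi$ is equivariant for the left action of $\Gamma$, and is countably additive on characteristic functions;
\item[(ii)] if $f$ is invariant under the right action of $\Gamma$, then $\Phi(f)\in\N^K$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose distinct elements $h_n\in\Lambda$ commuting with $K$. All limits in $n$ are taken along a fixed free ultrafilter. For $f\in\ell^\infty(\Gamma)$ put
\[\iota(f)=\sum_{x\in\Gamma}f(x)q_x,\qquad\Phi(f)=\lim_n\theta_{h_n}(\iota(f)),\]
where the limit is ultraweak. The map $\Phi$ is unital, positive and $\Gamma$-equivariant.

Since $\Lambda$ has a fundamental domain, its representation $U$ on $L^2(\N)$ is a multiple of the regular representation. For each $x$, the projections $\theta_{h_n}(q_x)$ therefore tend to $0$ weakly in $L^2(\N)$. Hence they tend to $0$ ultraweakly, and so strongly. It follows that $\Phi$ vanishes on $c_0(\Gamma)$ and is defined on $C(\Delta)$. For $\varphi\in\N_*$, the functional $\varphi\circ\Phi$ is a Radon measure on $\Delta$. We extend $\Phi$ to bounded Borel functions by $\varphi(\Phi(f))=\int f\,d(\varphi\circ\Phi)$. Then (i) holds.

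To prove (ii), fix $k\in K$ and put $q'_x=\theta_k(q_x)$ and $\iota'=\theta_k\circ\iota$. For $s\in\Gamma$ and a finite set $I\subset\Gamma$, define elements of $\N^\Gamma$ by
\[a_s=\sum_{x\in\Gamma}q_xq'_{xs},\qquad b_I=1-\sum_{s\in I}a_s.\]
The first sum converges because $(q_x)_x$ and $(q'_{xs})_x$ are orthogonal families. Since $qa_s=qq'_s$, the number
\[\varepsilon_I=\Tr_\Gamma(b_Ib_I^*)^{1/2}=\Bigl\|q\Bigl(1-\sum_{s\in I}q'_s\Bigr)\Bigr\|_2\]
tends to $0$ as $I$ increases to $\Gamma$. Write $f_s(x)=f(xs)$. We have $a_s\iota'(f)=\iota(f_s)a_s$, and therefore
\begin{equation}\label{eq-split}
\iota'(f)-\iota(f)=b_I\iota'(f)-\iota(f)b_I+\sum_{s\in I}\iota(f_s-f)a_s.
\end{equation}

Let $\xi$ and $\eta$ be vectors of the form $q_xb$, where $x\in\Gamma$, $b\in\N$ and $\|b\|\leq1$. Such vectors are total in $L^2(\N)$. Put $\xi_n=U_{h_n}^{-1}\xi$ and $\eta_n=U_{h_n}^{-1}\eta$. For $a\in\N^\Gamma$, the invariance of $\Tr_\Gamma$ under $\Lambda$ gives
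\[\|a\xi_n\|_2=\|\theta_{h_n}(a)\xi\|_2\leq\Tr_\Gamma(a^*a)^{1/2},\]
and similarly for $\eta_n$. In particular, $\|b_I\xi_n\|_2$ and $\|b_I^*\eta_n\|_2$ are at most $\varepsilon_I$. Define
\[\nu_s(f)=\lim_n\langle\iota(f)a_s\xi_n,\eta_n\rangle\qquad(f\in\ell^\infty(\Gamma)).\]
This bounded functional vanishes on $c_0(\Gamma)$, because $\|q_x\eta_n\|_2=\|\theta_{h_n}(q_x)\eta\|_2\to0$. It is thus a Radon measure on $\Delta$. As $k$ commutes with $h_n$, we have $\theta_k(\Phi(f))=\lim_n\theta_{h_n}(\iota'(f))$. Now (\ref{eq-split}) yields
\begin{equation}\label{eq-measure}
\Bigl|\bigl\langle(\theta_k(\Phi(f))-\Phi(f))\xi,\eta\bigr\rangle-\sum_{s\in I}\nu_s(f_s-f)\Bigr|\leq2\varepsilon_I\Tr(q)^{1/2}\|f\|_\infty
\end{equation}
for $f\in C(\Delta)$.

The expression inside the absolute value is the integral of $f$ against a Radon measure, and (\ref{eq-measure}) bounds the total variation of that measure. Hence (\ref{eq-measure}) holds for all bounded Borel functions $f$. If $f$ is right invariant, the sum over $I$ vanishes. Letting $I$ increase, we get $\theta_k(\Phi(f))=\Phi(f)$.
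\end{proof}

\subsection{Families indexed by curves}

\begin{assumption}
We denote by $(*)$ the following setting: $\Gamma$ is a subgroup of finite index in $\Gamma(M)$, $\Lambda$ is a discrete group, and $\N$ is a coupling of $\Gamma$ and $\Lambda$.
\end{assumption}

\begin{prop}\label{prop-curves}
Assume $(*)$. Let $K$ be a non-amenable subgroup of $\Lambda$ with infinite centralizer in $\Lambda$. Then $\N^K$ contains a $\Gamma$-equivariant positive partition indexed by $V$.
\end{prop}

\begin{proof}
Take $\psi$ and $\Phi$ from Lemmas \ref{lem-psi} and \ref{lem-limit}. For a bounded Borel function $f$ on $\partial C\sqcup S(M)$, put $\Phi'(f)=\Phi(f\circ\psi)$. As $\psi$ is right invariant, $\Phi'$ is a $\Gamma$-equivariant map into $\N^K$.

Suppose that $\Phi'(1_{\partial C})\neq0$. Let $\varphi$ be a faithful normal state on $\N$, and let $\mu_0$ be the restriction of the measure $\varphi\circ\Phi'$ to $\partial C$. A sum of all $\Gamma(M)$-translates of $\mu_0$ with suitable positive weights is a quasi-invariant probability measure $\mu$. The map $\Phi'$ vanishes on $\mu$-null subsets of $\partial C$. We therefore have $\Gamma$-equivariant positive maps
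\[\ell^\infty(\Gamma)\to\ell^\infty(\Gamma(M))\to L^\infty(\partial C,\mu)\to\N^K.\]
The first is obtained from a choice of coset representatives, the second from Theorem \ref{thm-kida} (iii), and the third from $\Phi'$. The first two are unital, so the composition is non-zero. The group $\Gamma$ is exact by Theorem \ref{thm-kida} (iv), and Lemma \ref{lem-amen} shows that $K$ is amenable. This is a contradiction.

Hence the elements $\Phi'(1_{\{\sigma\}})$, $\sigma\in S(M)$, have sum $1$. The elements
\[a_c=\sum_{\sigma\ni c}|\sigma|^{-1}\Phi'(1_{\{\sigma\}})\qquad(c\in V)\]
form the required partition.
\end{proof}

\section{Quantum automorphisms of the curve complex}\label{sec-quantum}

In this section we show that the quantum automorphisms of $C$ which will arise from couplings have commuting entries. We treat first the Farey graph, then the five-holed sphere, and finally an arbitrary surface by means of pants decompositions. Graphs are countable and simple. Von Neumann algebras are non-zero and have a faithful normal state.

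\subsection{Generalities}

\begin{defn}
A \emph{quantum isomorphism} between graphs $X$ and $Y$ is a family $(u_{xy})_{x\in X,\,y\in Y}$ of projections in a von Neumann algebra such that
\begin{enumerate}
\item[(Q1)] $\sum_yu_{xy}=1$ for each $x$, and $\sum_xu_{xy}=1$ for each $y$;
\item[(Q2)] $u_{xy}u_{x'y'}=0$ if exactly one of the relations $x\sim x'$ and $y\sim y'$ holds.
\end{enumerate}
If $X=Y$, we call it a \emph{quantum automorphism}. For $Z\subset X$, let $W(Z)$ be the von Neumann algebra generated by the $u_{xy}$ with $x\in Z$ and $y\in Y$. We say that two vertices $x,x'\in X$ \emph{commute} if $W(x)$ and $W(x')$ commute.
\end{defn}

Consider a relation between pairs of vertices which is defined in both graphs. We say that it is \emph{preserved} if, whenever $u_{xy}u_{x'y'}\neq0$, it holds for $(x,x')$ exactly when it holds for $(y,y')$. Equality is preserved by (Q1), and adjacency by (Q2).

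\begin{lem}\label{lem-pres}
\mbox{}
\begin{enumerate}
\item[(i)] If a relation is preserved, then so is the relation of being joined by a chain of $n$ related pairs.
\item[(ii)] Suppose that $u_{xy}u_{x'y'}\neq0$. Let $N$ and $N'$ be the sets of common neighbors of $x,x'$ and of $y,y'$, respectively. If both are finite, then $|N|=|N'|$.
\end{enumerate}
\end{lem}

\begin{proof}
Given a chain $x=x_0,\dots,x_n=x'$, we have $u_{xy}u_{x'y'}=\sum u_{x_0y_0}\cdots u_{x_ny_n}$, where $y_0=y$, $y_n=y'$, and the remaining indices are summed in turn. A non-zero term gives a chain from $y$ to $y'$. The converse is symmetric, and (i) follows. For (ii), the sum of $u_{xy}u_{zz'}u_{x'y'}$ over $(z,z')\in N\times N'$ equals both $|N|u_{xy}u_{x'y'}$ and $|N'|u_{xy}u_{x'y'}$.
\end{proof}

For a finite set $\tau$ of pairwise adjacent vertices, let $\Lk(\tau)$ be the graph spanned by the vertices adjacent to every member of $\tau$. For the empty set, it is the whole graph. For a vertex $m$, put $\St(m)=\{m\}\cup\Lk(m)$.

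\begin{lem}\label{lem-link}
Suppose that adjacent vertices of $X$ commute, and let $\tau=\{x_1,\dots,x_n\}$ consist of pairwise adjacent vertices. The non-zero projections $Q=u_{x_1y_1}\cdots u_{x_ny_n}$ form an orthogonal partition which generates $W(\tau)$ and commutes with $W(\Lk(\tau))$. For each such $Q$, the vertices of $\tau'=\{y_1,\dots,y_n\}$ are pairwise adjacent, and
\[(Qu_{xy})_{x\in\Lk(\tau),\,y\in\Lk(\tau')}\]
is a quantum isomorphism in the corner given by $Q$. Moreover, $Qu_{xy}=0$ if exactly one of $x\in\Lk(\tau)$ and $y\in\Lk(\tau')$ holds.
\end{lem}

\begin{proof}
The factors of $Q$ commute, so $Q=Qu_{x_jy_j}$ for every $j$. The last assertion then follows from (Q2), and it implies (Q1) for the restricted family. The other assertions are immediate.
\end{proof}

\subsection{The Farey graph}

The vertices of the Farey graph $\mathfrak F$ are the points of $\mathbb Q\cup\{\infty\}$. Reduced fractions $a/b$ and $a'/b'$ are adjacent if $|ab'-a'b|=1$. Every edge lies in two triangles, and any two triangles are joined by a sequence of triangles in which consecutive ones share an edge.

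The \emph{color} of a vertex is its image in the projective line over $\mathbb Z/2\mathbb Z$. Every triangle has all three colors. We call two vertices \emph{opposite} if they are the third vertices of the two triangles on some edge. Opposite vertices have the same color. By the connectedness of the set of triangles, any two vertices of the same color are joined by a chain of opposite pairs. The following facts are seen by moving one vertex to $\infty$, whose neighbors are the integers.
\begin{enumerate}
\item[(F1)] Two distinct vertices have at most two common neighbors. They are opposite if and only if they are non-adjacent and have exactly two.
\item[(F2)] Two distinct vertices of the same color have at most one common neighbor of each color.
\item[(F3)] Each vertex has infinitely many neighbors of each of the other two colors.
\end{enumerate}

\begin{prop}\label{prop-farey}
For every quantum automorphism of $\mathfrak F$, the algebra $W(\mathfrak F)$ is abelian, and it equals $W(Z)$ for every triangle $Z$.
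\end{prop}

\begin{proof}
By (F1) and Lemma \ref{lem-pres}, being opposite is preserved, and hence so is having the same color. We identify each color with the set of its vertices. For colors $r,s$ and vertices $x\in r$, $y'\in s$, consider the projections $P_1=\sum_{y\in s}u_{xy}$ and $P_2=\sum_{x'\in r}u_{x'y'}$. We have $P_1(1-P_2)=0$ and $(1-P_1)P_2=0$. Thus $P_1=P_2$, and this projection depends only on $r$ and $s$. Call it $v_{rs}$.

The rows and columns of the $3\times3$ matrix $(v_{rs})$ are orthogonal partitions. As is well known \cite{Wang}, the entries of such a matrix commute. Indeed, $v_{11}v_{22}v_{13}=v_{11}(1-v_{21}-v_{23})v_{13}=0$ and $v_{11}v_{22}v_{12}=0$, so that $v_{11}v_{22}=v_{11}v_{22}v_{11}$ is self-adjoint.

Let $x\in r$ and $y\in s$, so that $u_{xy}\leq v_{rs}$. We claim that $u_{xy}$ commutes with each $v_{r's'}$. This is clear if $r'=r$ or $s'=s$. Otherwise, it suffices to prove that
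\begin{equation}\label{eq-color}
u_{xy}v_{r's'}u_{xy''}=0\qquad(y''\neq y),
\end{equation}
for then $u_{xy}v_{r's'}=u_{xy}v_{r's'}u_{xy}$ is self-adjoint.

If $y''$ has a color $s''\neq s$, then (\ref{eq-color}) follows from $v_{rs}v_{r's'}v_{rs''}=0$. Suppose that $y''\in s$. For every neighbor $x'\in r'$ of $x$, we have
\begin{equation}\label{eq-neighbor}
u_{xy}v_{r's'}u_{xy''}=\sum_{y'\in s'}u_{xy}u_{x'y'}u_{xy''}.
\end{equation}
Only common neighbors $y'$ of $y$ and $y''$ contribute. By (F2) there is at most one such $y'$, and it does not depend on $x'$. By (F3), we can let $x'$ run through infinitely many vertices. Then $u_{x'y'}\to0$ strongly, while the left hand side of (\ref{eq-neighbor}) is constant. This proves (\ref{eq-color}) and the claim.

Now let $x\sim x'$ and $y\neq y''$. We have
\[u_{xy}u_{x'y'}u_{xy''}=0\qquad\text{for all }y'.\]
If $y$ and $y''$ have the same color, this follows from (\ref{eq-color}) and (\ref{eq-neighbor}), since the sum in (\ref{eq-neighbor}) has at most one non-zero term. If they have colors $s\neq s''$, it follows from the claim, which gives $v_{rs}u_{x'y'}v_{rs''}=0$. Hence $u_{xy}u_{x'y'}=u_{xy}u_{x'y'}u_{xy}$, and adjacent vertices commute.

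Finally, let $\{x_1,x_2,x_3\}$ and $\{x_1,x_2,x_4\}$ be the two triangles on an edge. Suppose that $Q=u_{x_1y_1}u_{x_2y_2}u_{x_3y_3}\neq0$. Then $\{y_1,y_2,y_3\}$ is a triangle; let $y_4$ be the other common neighbor of $y_1$ and $y_2$. By (Q2), $Qu_{x_4y}=0$ unless $y\in\{y_3,y_4\}$, and $Qu_{x_4y_3}=0$ by (Q1). Thus $Q\leq u_{x_4y_4}$. Since the projections $Q$ have sum $1$, we get $W(x_4)\subset W(\{x_1,x_2,x_3\})$. By connectedness, $W(\mathfrak F)=W(Z)$ for each triangle $Z$, and this algebra is abelian.
\end{proof}

\subsection{The five-holed sphere}

Let $P=C(M_{0,5})$. This graph has no triangles, and two distinct vertices have at most one common neighbor. For each vertex $m$, the set $\Lk(m)$ consists of the curves in a four-holed sphere. It becomes a copy of $\mathfrak F$ when curves with intersection number $2$ are joined. We call the triangles of this copy \emph{Farey triangles}.

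Arrange the five boundary components along a circle. The five curves which surround consecutive pairs form a pentagon $\Pi$ in $P$. We label its vertices $a_j$, $j\in\mathbb Z/5\mathbb Z$, so that $a_j\sim a_{j+1}$. Every edge of $P$ is a translate of $\{a_0,a_1\}$ under $\Gamma(M_{0,5})$, and every pair with intersection number $2$ in a link is a translate of $\{a_0,a_2\}$. Conversely, non-consecutive vertices of any pentagon in $P$ have intersection number $2$ (see \cite[Section 4]{Luo} and \cite{Kor}). In a graph without triangles, a closed walk of length $5$ is a pentagon. Therefore:
\begin{enumerate}
\item[(P)] Distinct vertices $c,c'\in\Lk(m)$ satisfy $i(c,c')=2$ if and only if they are joined by a walk of length $3$ in $P$.
\end{enumerate}

Let $h_j$ be the half twist about $a_j$, which exchanges the two boundary components surrounded by $a_j$. It fixes $\St(a_j)$ pointwise. For $k=j\pm2$, the curves $h_ja_k$ and $h_j^{-1}a_k$ are the third vertices of the two Farey triangles containing $a_j$ and $a_k$. The elements $h_j$ generate $\Gamma(M_{0,5})$, which is transitive on the vertices of $P$.

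\begin{prop}\label{prop-five}
Consider a quantum automorphism of $P$ for which adjacent vertices commute. Then $W(P)$ is abelian, and $W(P)=W(\St(m)\cup\St(m'))$ for every edge $\{m,m'\}$.
\end{prop}

\begin{proof}
Let $m\in P$ and $u_{mn}\neq0$. By Lemma \ref{lem-link}, Lemma \ref{lem-pres} (i) and (P), the projections $u_{mn}u_{cd}$ with $c\in\Lk(m)$ and $d\in\Lk(n)$ form a quantum isomorphism between two copies of $\mathfrak F$. Proposition \ref{prop-farey} then gives:
\begin{enumerate}
\item[(a)] $W(\St(m))$ is abelian, and equals $W(\{m\}\cup Z)$ for each Farey triangle $Z$ in $\Lk(m)$.
\end{enumerate}
In particular, vertices at distance at most $2$ commute. We also have:
\begin{enumerate}
\item[(b)] If $m$ is the common neighbor of distinct vertices $c$ and $c'$, then $W(m)\subset W(\{c,c'\})$.
\end{enumerate}
Indeed, suppose that the projection $Q=u_{cd}u_{c'd'}$ is non-zero. By Lemma \ref{lem-pres} (i), the distinct vertices $d,d'$ have a common neighbor $n$, which is unique. Hence $Q=u_{cd}u_{mn}u_{c'd'}$. Then $Q=Qu_{mn}Q$, that is, $Q\leq u_{mn}$. As the projections $Q$ have sum $1$, (b) follows.

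Let $\mathcal D$ be a von Neumann algebra containing $W(\Pi\cup\St(a_1))$, and put $Y=\{c\in P:W(c)\subset\mathcal D\}$. We claim that $Y=P$.

The curve $h_0a_2$ lies in $\St(a_1)\subset Y$. The curve $h_0a_3$ is the common neighbor of $h_0a_2$ and $h_0a_4=a_4$, so it lies in $Y$ by (b). Now $\{a_0,a_3,h_0a_3\}$ is a Farey triangle in $\Lk(a_4)$, and (a) shows that $\St(a_4)\subset Y$. Repeating this argument, we find that $Y$ contains the stars of all five vertices of $\Pi$. The same reasoning applies to a translate of $\Pi$: if $Y$ contains it and the star of one of its vertices, then $Y$ contains the stars of all its vertices.

The set $\St(a_{j-1})\cup\St(a_{j+1})$ contains $\Pi$ and is invariant under $h_j$. Hence $Y$ contains the pentagon $h_j^{\pm1}\Pi$, together with the star of its vertex $a_j$. So $Y$ contains the stars of all vertices of $h_j^{\pm1}\Pi$. The same step leads from $\gamma\Pi$ to $\gamma h_j^{\pm1}\Pi$. By induction on word length, $Y$ contains $\gamma\Pi$ for all $\gamma\in\Gamma(M_{0,5})$. This proves the claim.

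Put $b=h_0a_2$. By (a) and the claim, $W(P)=W(\Pi\cup\{b\})$. The vertex $b$ is adjacent to $a_1$, and so is within distance $2$ of $a_0$, $a_1$ and $a_2$. Since $h_0$ fixes $a_4$, it is at distance $2$ from $a_4$. Since $b$ is one of $h_2^{\pm1}a_0$ and $h_2$ fixes $a_3$, it is at distance $2$ from $a_3$. Thus any two vertices of $\Pi\cup\{b\}$ commute, and $W(P)$ is abelian.

For the last assertion, we may choose $\Pi$ so that $\{m,m'\}=\{a_0,a_1\}$. The two stars contain $a_4,a_0,a_1,a_2$, and $W(a_3)\subset W(\{a_2,a_4\})$ by (b). The claim now applies to $\mathcal D=W(\St(a_0)\cup\St(a_1))$.
\end{proof}

\subsection{General surfaces}

\begin{thm}\label{thm-classical}
Let $(u_{cd})$ be a quantum automorphism of $C$ for which adjacent vertices commute. Then all the $u_{cd}$ commute. The projections $E_g=\bigwedge_{d\in V}u_{gd,d}$, $g\in G$, form an orthogonal partition, and
\[u_{cd}=\sum_{g\in G,\ gd=c}E_g.\]
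\end{thm}

\begin{proof}
Let $\tau$ be a simplex with $\kappa(M)-1$ vertices; it is empty if $\kappa(M)=1$. Cut $M$ along $\tau$ and discard the pairs of pants. There are two possibilities. Either one component remains, of type $(0,5)$ or $(1,2)$, and then $\Lk(\tau)\cong P$ by Theorem \ref{thm-aut}. Or two components remain, each of type $(0,4)$ or $(1,1)$, and then $\Lk(\tau)$ is a complete bipartite graph. We say that $\tau$ is of the \emph{first} or of the \emph{second kind}, respectively.

The graph $P$ has vertices at distance greater than $2$. By Lemma \ref{lem-pres} (i), it is not quantum isomorphic to a complete bipartite graph. Hence if $\tau$ is of the first kind, then so is every $\tau'$ appearing in Lemma \ref{lem-link}. We apply Proposition \ref{prop-five} in each corner and conclude that $W(\tau\cup\Lk(\tau))$ is abelian. We also conclude that, for every edge $\{m,m'\}$ of $\Lk(\tau)$,
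\begin{equation}\label{eq-link}
W(\Lk(\tau))\subset W\bigl(\tau\cup\Lk(\tau\cup\{m\})\cup\Lk(\tau\cup\{m'\})\bigr).
\end{equation}
The inclusion (\ref{eq-link}) holds trivially if $\tau$ is of the second kind.

For a pants decomposition $\sigma$, put
\[N(\sigma)=\bigcup_{m\in\sigma}\Lk(\sigma\setminus\{m\}).\]
This set contains $\sigma$. We show that $W(N(\sigma))$ is abelian. Let $c\in\Lk(\sigma\setminus\{m\})$ and $c'\in\Lk(\sigma\setminus\{m'\})$. If $m\neq m'$, then both curves lie in $\Lk(\tau)$ for $\tau=\sigma\setminus\{m,m'\}$. They commute if $\tau$ is of the first kind, and they are adjacent if it is of the second kind. If $m=m'$, cut $M$ along $\sigma\setminus\{m\}$, and let $m''\in\sigma$ be a boundary curve of the component containing $m$. Such a curve exists because $M$ is connected and $\kappa(M)>0$. Then $\sigma\setminus\{m,m''\}$ is of the first kind and its link contains $c$ and $c'$. So they commute in this case too.

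Suppose that a pants decomposition $\sigma'$ is obtained from $\sigma$ by replacing one curve. For each $m'\in\sigma'$, there is $\tau\subset(\sigma\cap\sigma')\setminus\{m'\}$ with $\kappa(M)-1$ vertices, and we have $\Lk(\sigma'\setminus\{m'\})\subset\Lk(\tau)$. By (\ref{eq-link}) for the edge $\sigma\setminus\tau$, we get $W(\Lk(\tau))\subset W(N(\sigma))$. Thus $W(N(\sigma'))\subset W(N(\sigma))$. Any two pants decompositions are joined by a finite sequence of such replacements \cite{HT}, \cite{HLS}, and every curve belongs to a pants decomposition. Hence $W(C)=W(N(\sigma))$, which is abelian.

Write $W(C)=L^\infty(\Omega,\mu)$ for a probability space $(\Omega,\mu)$. By (Q1) and (Q2), for almost every $\omega$ there is a unique $g_\omega\in G$ such that $u_{cd}(\omega)=1$ exactly when $g_\omega d=c$. Then $E_g$ is the characteristic function of $\{\omega:g_\omega=g\}$. Since $G$ is countable, the remaining assertions follow.
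\end{proof}

\section{Self couplings of the mapping class group}\label{sec-self}

In this section we assume $(*)$ and that $\Lambda$ is a second copy of $\Gamma$. We keep the two letters in order to distinguish the two actions. Our goal is the following:

\begin{thm}\label{thm-taut}
There is an orthogonal partition $(E_g)_{g\in G}$ in $\N$ such that $\theta_{(\gamma,\lambda)}(E_g)=E_{\gamma g\lambda^{-1}}$ for all $\gamma\in\Gamma$, $\lambda\in\Lambda$ and $g\in G$.
\end{thm}

We obtain it from a quantum automorphism of $C$, which is constructed in the next two lemmas.

\begin{lem}\label{lem-magic}
There is a family $(u_{cd})_{c,d\in V}$ of projections in $\N$ which satisfies {\rm(Q1)} and $\theta_{(\gamma,\lambda)}(u_{cd})=u_{\gamma c,\lambda d}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem-twist} (ii), Proposition \ref{prop-curves} applies to $K=\Lambda_d$. Apply it to one curve $d$ in each $\Lambda$-orbit, and translate the result by $\Lambda$. This gives a $(\Gamma\times\Lambda)$-equivariant family $(a_{cd})$ of positive elements with $\sum_ca_{cd}=1$ for each $d$. Exchanging the two groups, we obtain an equivariant family $(b_{cd})$ of positive elements with $\sum_db_{cd}=1$ for each $c$.

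The element $a_{cd}$ is fixed by $\Gamma_c\times\Lambda_d$, and $\Tr_{\Gamma_c}(a_{cd})<\infty$ by Lemma \ref{lem-mass} (i). The family $(b_{cd'})_{d'\in V}$ is a $\Lambda_d$-equivariant positive partition in $\N^{\Gamma_c}$. Every $d'\neq d$ has an infinite $\Lambda_d$-orbit by Lemma \ref{lem-twist} (i). Lemma \ref{lem-mass} (ii) shows that $a_{cd}b_{cd'}=0$ for $d'\neq d$, and therefore $a_{cd}=a_{cd}b_{cd}$. By symmetry, $b_{cd}=b_{cd}a_{cd}$. Taking adjoints, we see that $a_{cd}=b_{cd}$ and that this element is a projection. We call it $u_{cd}$.
\end{proof}

\begin{lem}\label{lem-adjacent}
The family $(u_{cd})$ is a quantum automorphism of $C$ for which adjacent vertices commute.
\end{lem}

\begin{proof}
Put $y=u_{cd}u_{c'd'}$, $L=\Gamma_c\cap\Gamma_{c'}$ and $K=\Lambda_d\cap\Lambda_{d'}$. We first show that $yu_{c''d''}=0$ in each of the following cases:
\begin{enumerate}
\item[(a)] $c''$ is fixed by $L$, and $d''$ has an infinite $K$-orbit;
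\item[(b)] $d''$ is fixed by $K$, and $c''$ has an infinite $L$-orbit.
\end{enumerate}
For fixed $d$ and $d'$, the elements $u_{c'd'}u_{cd}u_{c'd'}$ form a $\Gamma$-equivariant positive partition indexed by $(c,c')\in V^2$. Hence $\Tr_L(y^*y)<\infty$ by Lemma \ref{lem-mass} (i), and $y^*y$ is fixed by $L\times K$. In case (a), Lemma \ref{lem-mass} (ii) applies to the partition $(u_{c''j})_{j\in V}$. It gives $y^*yu_{c''d''}=0$, and so $yu_{c''d''}=0$. Case (b) is symmetric.

Suppose that $c\sim c'$ and that $d,d'$ are not adjacent. If $d=d'$, then $y=0$ by (Q1). Otherwise $i(d,d')\neq0$. The curves $d_1=T_dd'$ and $d_2=T_d^2d'$ are fixed by $K$, and $d',d_1,d_2$ are distinct. By (b) and Lemma \ref{lem-twist} (i), we have $yu_{c''d_n}=0$ for $c''\notin\{c,c'\}$ and $n=1,2$. Also $yu_{c'd_n}=0$ by (Q1). Thus $y=yu_{cd_1}$ and $y=yu_{cd_2}$. Since $u_{cd_1}u_{cd_2}=0$, we get $y=0$. Together with the symmetric statement, this proves (Q2).

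Finally, suppose that $c\sim c'$ and $y\neq0$, so that $d\sim d'$. By (a) and Lemma \ref{lem-twist} (i), we have $yu_{cd''}=0$ for $d''\notin\{d,d'\}$. Also $yu_{cd'}=0$ by (Q1). Hence $y=yu_{cd}=u_{cd}u_{c'd'}u_{cd}$ is self-adjoint, which means that $u_{cd}$ and $u_{c'd'}$ commute.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-taut}]
Apply Theorem \ref{thm-classical} to $(u_{cd})$. The resulting partition satisfies
\[\theta_{(\gamma,\lambda)}(E_g)=\bigwedge_{d\in V}u_{\gamma gd,\lambda d}=E_{\gamma g\lambda^{-1}}.\qedhere\]
\end{proof}

\section{Classification}\label{sec-class}

\subsection{Couplings with an arbitrary group}

In Furman's argument \cite{Fur}, a homomorphism is obtained from a self coupling by fixing one variable in a function of two variables. To do so here, we must first show that the relevant projections come from an abelian subalgebra of the coupling.

\begin{thm}\label{thm-coupling}
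Let $\Gamma$ be a subgroup of finite index in $G$, and let $\N$ be a coupling of $\Gamma$ and a discrete group $\Lambda$. Then there are a homomorphism $\rho\colon\Lambda\to G$, with finite kernel and image of finite index, and an orthogonal partition $(F_g)_{g\in G}$ in $\N$ such that
\[\theta_{(\gamma,\lambda)}(F_g)=F_{\gamma g\rho(\lambda)^{-1}}.\]
Moreover,
\begin{equation}\label{eq-trace}
\Tr(q)=\sum_{\Gamma g\in\Gamma\backslash G}\Tr(F_g),\qquad|\ker\rho|\Tr(\hat q)=\sum_{g\rho(\Lambda)\in G/\rho(\Lambda)}\Tr(F_g).
\end{equation}
\end{thm}

\begin{proof}
In Steps 1--4 we assume that $\Gamma\leq\Gamma(M)$.

\smallskip
\emph{Step 1: a self coupling.} Let $\Lambda$ act diagonally on $\N\vt\N$. This action has the fundamental domain $1\otimes\hat q$. We equip $(\N\vt\N)^\Lambda$ with the trace $\Tr_\Lambda$ and the action of $\Gamma\times\Gamma$ on the two legs. The projection $\sum_{\lambda}\theta_\lambda(q)\otimes\theta_\lambda(\hat q)$ is a fundamental domain for the first copy of $\Gamma$, and its trace is $\Tr(q)\Tr(\hat q)$. In particular $\Tr_\Lambda$ is semifinite. By symmetry, $(\N\vt\N)^\Lambda$ is a self coupling of $\Gamma$.

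Let $(E_g)_{g\in G}$ be the partition of this coupling given by Theorem \ref{thm-taut}. By Lemma \ref{lem-unique}, the flip of the two legs sends $E_g$ to $E_{g^{-1}}$. For distinct $j,k\in\{1,2,3\}$, let $E^{jk}_g\in\N\vt\N\vt\N$ be $E_g$ with its first leg in position $j$ and its second leg in position $k$. Then $E^{kj}_g=E^{jk}_{g^{-1}}$.

\smallskip
\emph{Step 2: commutation.} Let $\Gamma_j$ denote the copy of $\Gamma$ acting on the $j$-th leg of $\N\vt\N\vt\N$, and let $\Lambda$ act diagonally. The group $\Gamma_2\times\Lambda$ has the fundamental domain $1\otimes q\otimes\hat q$. Let $\mathcal K$ be its fixed point algebra, with the trace $\Tr_{\Gamma_2\times\Lambda}$. The projection $\sum_\lambda\theta_\lambda(q)\otimes1\otimes\theta_\lambda(\hat q)$ is a fundamental domain for $\Gamma_1$ in $\mathcal K$, and its trace is $\Tr(q)^2\Tr(\hat q)$. By symmetry, $\mathcal K$ is a coupling of $\Gamma_1$ and $\Gamma_3$. Both of the families
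\[E^{13}_g\qquad\text{and}\qquad\sum_{a,b\in G,\ ab=g}E^{23}_bE^{12}_aE^{23}_b\qquad(g\in G)\]
are $(\Gamma_1\times\Gamma_3)$-equivariant positive partitions in $\mathcal K$. They coincide by Lemma \ref{lem-unique}. Hence $E^{23}_bE^{12}_aE^{23}_b\leq E^{13}_{ab}$, which means that
\begin{equation}\label{eq-cocycle}
E^{12}_aE^{23}_b=E^{12}_aE^{23}_bE^{13}_{ab}.
\end{equation}
It follows that $E^{12}_aE^{23}_{b'}E^{13}_{ab}=0$ for $b'\neq b$. Summing over $b'$, we obtain $E^{12}_aE^{13}_{ab}=E^{12}_aE^{23}_b$. The same identity holds after any permutation of the three legs.

Put $X=E^{12}_a$, $Y=E^{23}_b$ and $Z=E^{13}_{ab}$. The identities for the orderings $(1,2,3)$, $(3,1,2)$ and $(2,3,1)$ read $XY=XZ$, $ZX=ZY$ and $YZ=YX$. Therefore
\[XY=XZ=(ZX)^*=(ZY)^*=YZ=YX.\]
So $E^{12}_a$ commutes with $E^{23}_b$ for all $a,b\in G$.

\smallskip
\emph{Step 3: the homomorphism.} Let $\mathcal D\subset\N$ be the von Neumann algebra generated by the slices $(\mathrm{id}\otimes\varphi)(E_g)$, where $\varphi\in\N_*$ and $g\in G$. By the flip symmetry, the slices $(\varphi\otimes\mathrm{id})(E_g)$ form the same set. Slicing the commutation relation of Step 2 in the first and third legs, we see that $\mathcal D$ is abelian. By Tomiyama's slice map theorem, $E_g\in\mathcal D\vt\mathcal D$.

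Write $\mathcal D=L^\infty(\Omega,\mu)$ for a probability space $(\Omega,\mu)$. The partition $(E_g)$ is given by a measurable map $\alpha\colon\Omega\times\Omega\to G$. By (\ref{eq-cocycle}), we have $\alpha(x,y)\alpha(y,z)=\alpha(x,z)$ almost everywhere. Choose $z$ such that $f(x)=\alpha(x,z)$ is measurable and this identity holds for almost every $(x,y)$. Then $\alpha(x,y)=f(x)f(y)^{-1}$. If $F_g$ denotes the characteristic function of $f^{-1}(g)$, this says that
\begin{equation}\label{eq-factor}
E_g=\sum_{h\in G}F_{gh}\otimes F_h.
\end{equation}

Fix $h_0$ with $F_{h_0}\neq0$. Applying $\theta_\gamma\otimes\mathrm{id}$ to $E_g(1\otimes F_{h_0})=F_{gh_0}\otimes F_{h_0}$, we get $\theta_\gamma(F_{gh_0})=F_{\gamma gh_0}$. Thus $(F_g)$ is $\Gamma$-equivariant.

For $\lambda\in\Lambda$, the partition $F'_g=\theta_\lambda(F_g)$ also satisfies (\ref{eq-factor}), because $E_g$ is $\Lambda$-invariant. Choose $h$ with $F'_hF_{h_0}\neq0$. Computing $(1\otimes F'_h)E_g(1\otimes F_{h_0})$ in two ways, we obtain
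\[F'_{gh}\otimes F'_hF_{h_0}=F_{gh_0}\otimes F'_hF_{h_0}\qquad(g\in G).\]
Hence there is $\rho(\lambda)\in G$ with $\theta_\lambda(F_g)=F_{g\rho(\lambda)^{-1}}$ for all $g$. It is unique because the non-zero $F_g$ are distinct. Consequently $\rho$ is a homomorphism.

\smallskip
\emph{Step 4: finiteness.} By equivariance,
\[\Tr(F_g)=\sum_{\gamma\in\Gamma}\Tr(\theta_\gamma(q)F_g)=\sum_{h\in\Gamma g}\Tr(qF_h),\]
\[\Tr(F_g)=\sum_{\lambda\in\Lambda}\Tr(\theta_\lambda(\hat q)F_g)=|\ker\rho|\sum_{h\in g\rho(\Lambda)}\Tr(\hat qF_h).\]
The first line shows that $\Tr(F_g)<\infty$. The second line for $g=h_0$ then shows that $\ker\rho$ is finite. Summing over cosets, we obtain (\ref{eq-trace}). The function $g\mapsto\Tr(F_g)$ is a positive constant on $\Gamma h_0$. By (\ref{eq-trace}), only finitely many cosets $g\rho(\Lambda)$ meet $\Gamma h_0$. As $\Gamma$ has finite index in $G$, so does $\rho(\Lambda)$.

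\smallskip
\emph{Step 5: the general case.} Put $\Gamma_0=\Gamma\cap\Gamma(M)$, a normal subgroup of finite index in $\Gamma$. Then $\N$ is a coupling of $\Gamma_0$ and $\Lambda$, and the preceding steps give $\rho$ and $(F_g)$. For $\gamma\in\Gamma$, the partition $(\theta_\gamma(F_{\gamma^{-1}g}))_{g\in G}$ is again $(\Gamma_0\times\Lambda)$-equivariant. It equals $(F_g)$ by Lemma \ref{lem-unique}. Thus $(F_g)$ is $\Gamma$-equivariant, and (\ref{eq-trace}) follows as in Step 4.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The groups $\Gamma(M)$ and $G$ are almost isomorphic, hence von Neumann equivalent. If $\Lambda$ is von Neumann equivalent to $\Gamma(M)$, then Theorem \ref{thm-coupling} for $\Gamma=G$ gives the required homomorphism. Conversely, such a homomorphism makes $\Lambda$ almost isomorphic to $\Gamma(M)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-class}]
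For each of the three pairs, the two groups are almost isomorphic. For the first pair, both are almost isomorphic to $SL(2,\mathbb Z)$; for the other two, see Theorem \ref{thm-aut}.

Conversely, suppose that $\Gamma(M^1)$ and $\Gamma(M^2)$ are von Neumann equivalent. If $\kappa(M^1)=\kappa(M^2)=0$, the types form the first pair. Otherwise the groups are almost isomorphic by Theorem \ref{thm-main}. Then both complexities are positive, since $\Gamma(M)$ contains $\mathbb Z^2$ when $\kappa(M)>0$ and $SL(2,\mathbb Z)$ does not. By \cite[Theorem 1.2]{Kida2}, the only pairs of distinct types of positive complexity with measure equivalent mapping class groups are the second and the third.
\end{proof}

\subsection{Group von Neumann algebras}

\begin{proof}[Proof of Theorem \ref{thm-wstar}]
By Lemma \ref{lem-twist} (iii), $L\Gamma$ is a factor. Hence $L\Lambda$ is a factor too, and $\Lambda$ has no non-trivial finite normal subgroup. The isomorphism $\Theta$ gives an $L\Gamma$-$L\Lambda$-bimodule $\mathcal H$ of left dimension $t$ and right dimension $1/t$. The formulas $\xi\mapsto u_\gamma\xi$ and $\xi\mapsto\xi\Theta(v_\lambda)^*$ define commuting unitary representations of $\Gamma$ and $\Lambda$ on $\mathcal H$. Let $(R,\tau)$ be the hyperfinite $\mathrm{II}_1$ factor. As in \cite{IPR}, we let $\Gamma\times\Lambda$ act on $\N=\mathbb B(\mathcal H)\vt R$ by conjugation in the first leg, and use the product of the usual trace and $\tau$.

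We check that $\Gamma$ has a fundamental domain of trace $t$. Write $\mathcal H=z(\ell^2(\Gamma)\otimes\mathbb C^n)$, where $z$ is a projection of trace $t$ in $(L\Gamma)'\otimes M_n(\mathbb C)$. Here $M_n(\mathbb C)$ carries its non-normalized trace. In the factor $(L\Gamma)'\otimes M_n(\mathbb C)\vt R$, the projection $z\otimes1$ is equivalent to $1\otimes z'$ for some projection $z'\in M_n(\mathbb C)\otimes R$ of trace $t$. This equivalence identifies $\N$ with $\mathbb B(\ell^2(\Gamma))\vt z'(M_n(\mathbb C)\otimes R)z'$, preserving the trace and the action of $\Gamma$. The tensor product of $z'$ with the projection onto $\mathbb C\delta_e$ is the desired fundamental domain. In the same way, $\Lambda$ has a fundamental domain of trace $1/t$.

Let $\rho$ and $(F_g)$ be given by Theorem \ref{thm-coupling}. The homomorphism $\rho$ is injective. The elements $(\mathrm{id}\otimes\tau)(F_g)\otimes1$ form an equivariant positive partition, which equals $(F_g)$ by Lemma \ref{lem-unique}. We may therefore regard each $F_g$ as a projection in $\mathbb B(\mathcal H)$, and its trace is an integer. By (\ref{eq-trace}), both $t$ and $1/t$ are integers. Thus $t=1$, and we can take $\mathcal H=L^2(L\Gamma)$.

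Choose $g_0$ with $F_{g_0}\neq0$. By (\ref{eq-trace}), $F_{g_0}$ has rank one, and
\[\Gamma g_0=\{g\in G:F_g\neq0\}=g_0\rho(\Lambda).\]
Hence $\delta(\lambda)=g_0\rho(\lambda)g_0^{-1}$ defines an isomorphism from $\Lambda$ onto $\Gamma$. Let $w\in L^2(L\Gamma)$ be a unit vector in the range of $F_{g_0}$. The vectors $u_\gamma w$ lie in the ranges of the projections $F_{\gamma g_0}$, so they are orthonormal. This says that $ww^*\in L^1(L\Gamma)$ has the same Fourier coefficients as $1$. Thus $w$ is a unitary in $L\Gamma$.

The element $(\delta(\lambda),\lambda)$ fixes $F_{g_0}$. Therefore $u_{\delta(\lambda)}w\Theta(v_\lambda)^*$ is a scalar multiple of $w$, that is, $\Theta(v_\lambda)=\chi(\lambda)w^*u_{\delta(\lambda)}w$ with $|\chi(\lambda)|=1$. Since $\Theta$ and $\delta$ are multiplicative, $\chi$ is a character.
\end{proof}

\end{document}
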